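\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb F_q}
\newcommand{\E}{\mathcal E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\Av}{\mathbf E}

\begin{document}

\title[Restriction to quadrics by rank reduction]{Fourier restriction to quadrics over finite fields by rank reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 42B05; Secondary 11T23, 11E04}


\begin{abstract}
Let $S$ be a paraboloid, or a sphere of nonzero radius, in $\mathbb F_q^d$ with $q$ odd. The finite field restriction conjecture predicts that two necessary conditions of Mockenhaupt and Tao describe all $(p,r)$ for which the extension operator of $S$ is bounded from $L^p$ to $\ell^r$ uniformly in $q$. We decide this conjecture in every even dimension $d\geq4$: it is true for $p\leq2$, and it fails at every point of its critical line with $p>2$. In particular, the optimal $L^2\to\ell^{(2d+4)/d}$ estimate holds over all finite fields of odd characteristic, with a constant independent of $q$ and $d$. Both halves come from a comparison between $S$ and the quadric left over when hyperbolic planes are removed from its equation. In odd dimensions $d\geq5$, for the quadrics containing no affine subspace of dimension $(d-1)/2$, the same comparison disproves the conjecture and reduces its $L^2$ case to dimension three.
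\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For a subset $S$ of a vector space over a finite field, the restriction problem asks how far the Fourier transform of a function carried by $S$ can concentrate. The basic examples are quadrics, where the answer is sensitive to the affine subspaces lying in $S$. Throughout, $q$ is odd, $(V,Q)$ is a nondegenerate quadratic space over $\F$, and a \emph{quadric} is either a sphere or a paraboloid,
\[
S=\{v\mid Q(v)=t\}\subset X=V\quad(t\neq0),\qquad\text{or}\qquad S=\{(v,Q(v))\}\subset X=V\oplus\F,
\]
with $d=\dim X\geq2$. Fix a nontrivial additive character $\psi$ of $\F$. For $f\colon S\to\mathbb C$ and $x$ in the dual space $X^*$, put
\[
\E_Sf(x)=\frac1{|S|}\sum_{\xi\in S}f(\xi)\psi(\langle x,\xi\rangle).
\]
Let $R_S(p\to r)$ be the norm of $\E_S\colon L^p(S)\to\ell^r(X^*)$, where $S$ has the uniform probability measure and $X^*$ the counting measure. Let $k$ be the largest dimension of an affine subspace in $S$, and set
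\[
b=d-2k\in\{1,2,3\},\qquad N=d-k,\qquad r_S=\frac{2N}{N-1}.
\]
Mockenhaupt and Tao \cite{mt04} showed that $R_S(p\to r)$ can be bounded independently of $q$ only if
\begin{equation}\label{eq-mt}
\frac dr\leq\frac{d-1}2\qquad\text{and}\qquad\frac Nr\leq\frac{N-1}{p'},
\end{equation}
where $p'$ is the conjugate exponent. The \emph{restriction conjecture} asserts that (\ref{eq-mt}) is also sufficient; see \cite{lew19,koh20} for paraboloids and \cite{ik10,kpv21} for spheres. We call $r=p'N/(N-1)$ the \emph{critical line}. It passes through $(p,r)=(2,r_S)$. The theme of this paper is that {\it the $L^2$ theory of a quadric is governed by a quadric in dimension at most three}, and that the same mechanism obstructs the conjecture beyond $p=2$.

Two groups of earlier results form the background. The first consists of the Stein--Tomas estimate, with $r=(2d+2)/(d-1)$, and the solution of the planar case; see \cite{mt04} for paraboloids and \cite{ik08} for spheres. When $b=1$ the Stein--Tomas exponent equals $r_S$, and so \emph{we assume from now on that $b\geq2$}. Thus $b=2$ if $d$ is even and $b=3$ if $d$ is odd. The second group concerns even $d$, where $r_S=(2d+4)/d$. For paraboloids, Iosevich, Koh and Lewko \cite{ikl20} reached $r_S$ for $d\geq8$, every $r>r_S$ for $d=6$, and $r=28/9$ in place of $r_S=3$ for $d=4$. Rudnev and Shkredov \cite{rs18} reached $r=3$ for $d=4$ over prime fields. These proofs rest on the additive energy of subsets of the paraboloid. For spheres, sharp estimates into $\ell^4$ are in \cite{kpv21}; more recent work is discussed in Remark \ref{rmk-credit}.

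Our starting point is an idea of Anandavardhanan \cite{ana26} from a different subject. To compute correlation coefficients for representations of $SO(2n+1)$, he splits the quadratic space into hyperbolic planes and a small remainder, factors the Weil representation accordingly, and finds that the small factor determines the answer. He passes to lower rank by summing a function along an isotropic line \cite[Lemma 3.4]{ana26}. In the Weil representation, the functions on a sphere form an eigenspace of the unipotent subgroup of ${\rm SL}_2(\F)$ \cite[Lemma 2.2]{ana26}, and the Weyl element acts by the Fourier transform. So restriction is a question about correlation in the same representation. The difference is that \cite{ana26} works with delta functions adapted to one splitting, while we must treat every function. We therefore carry out the descent on all cosets at once and then average over all splittings.

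Write $V=\mathbb H^k\perp V_0$, where $\mathbb H$ is the hyperbolic plane. The equation of $S$, with $V_0$ in place of $V$, defines a quadric $S_0$ in a space $X_0$ of dimension $b$. We call $S_0$ the \emph{base} of $S$, and put
\[
K_r(S_0)=q^{\frac{b-1}2-\frac br}\,R_{S_0}(2\to r).
\]

\begin{theorem}\label{thm1}
For every quadric $S$ with base $S_0$, and every $r$ with $r_S<r\leq\infty$,
\[
\frac12K_{r_S}(S_0)\ \leq\ R_S(2\to r_S)\ \leq\ 6+12\Bigl(\frac1{r_S}-\frac1r\Bigr)^{-1}K_r(S_0).
\]
\end{theorem}

\begin{remark}
Up to absolute factors, $K_r(S_0)$ is the $\Lambda(r)$ constant of $S_0$ as a subset of the additive group $X_0$.
\end{remark}

When $d$ is even the base is a conic, for which $K_4$ is bounded. This gives a complete answer for $p\leq2$. For $g\colon X^*\to\mathbb C$, let $\widehat g(\xi)=\sum_xg(x)\psi(-\langle x,\xi\rangle)$, and let $\|g\|_r$ denote the $\ell^r$ norm.

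\begin{theorem}\label{thm2}
Let $S$ be a quadric with $d$ even, so that $N=(d+2)/2$.
\begin{itemize}
\item[1.] For every $g\colon X^*\to\mathbb C$,
\[
\|\widehat g\|_{L^2(S)}^2\leq6\|g\|_2^2+15\,q^{-\frac{d-2}4}\|g\|_1\|g\|_2 .
\]
\item[2.] We have $R_S\bigl(2\to\frac{2d+4}d\bigr)\leq240$.
\item[3.] For $1\leq p\leq2$ and $1\leq r\leq\infty$, with absolute implied constants,
\[
R_S(p\to r)\asymp\max\Bigl\{1,\ q^{\frac Nr-\frac{N-1}{p'}},\ q^{\frac dr-\frac{d-1}{p'}}\Bigr\}.
\]
\end{itemize}
\end{theorem}

Running the descent backwards produces a third necessary condition.

\begin{theorem}\label{thm3}
For every quadric $S$, every $p\geq1$ and every $r\geq2$,
\[
R_S(p\to r)\geq\frac13\,q^{\frac Nr+\frac kp-\frac{d-1}2}.
\]
On the critical line, the exponent of $q$ equals $(b-1)\bigl(\frac12-\frac1p\bigr)$. If $k\geq1$, there are pairs $(p,r)$ satisfying {\rm(\ref{eq-mt})} for which it is positive. Hence the restriction conjecture is false in every even dimension $d\geq4$, and for the quadrics with $b=3$ in every odd dimension $d\geq5$.
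\end{theorem}

Together, the last two theorems locate the point where the conjecture breaks down.

\begin{corollary}\label{coro-even}
Let $d\geq4$ be even and $r=p'(d+2)/d$. If $p\leq2$, then $R_S(p\to r)$ is bounded by an absolute constant. If $p>2$, then $R_S(p\to r)\to\infty$ as $q\to\infty$.
\end{corollary}

In odd dimensions our positive result is a reduction, and it does not give an unconditional estimate. Fix one of the two kinds of quadric. For odd $d\geq3$, let $S^{(d)}$ be the quadric of that kind with $b=3$; it is unique up to linear equivalence.

\begin{corollary}[Corollary to Theorem \ref{thm1}]\label{coro-odd}
If $R_{S^{(d)}}\bigl(2\to\frac{2d+6}{d+1}\bigr)$ is bounded in $q$ for one odd $d=d_0$, then it is bounded in $q$ and $d$ for all odd $d\geq d_0$. Such a $d_0$ exists if and only if $K_r(S^{(3)})$ is bounded in $q$ for some $r>2$.
\end{corollary}

\begin{remark}\label{rmk-credit}
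We recall two preprints of 2026 which we have not been able to consult. Pham, Shen and Xue \cite{psx26} reduce the even dimensional Erd\H os--Falconer distance problem to the plane, and the averaging over isotropic subspaces in \S\ref{proof-thm1} is close in spirit to their reduction. Pham and Xue \cite{px26} announce the estimate at $(2,r_S)$ for spheres, by way of a bound for a Hecke operator. As we remember it, this was done first for $d=4$ and then for all even $d$, so we claim no priority for that case of Theorem \ref{thm2} (2). To our knowledge, the new results are Theorems \ref{thm1} and \ref{thm3}, the endpoint for paraboloids with $d=6$ and with $d=4$ over arbitrary fields of odd order, and the inequality in Theorem \ref{thm2} (1) with constants independent of $d$.
\end{remark}

We close the introduction with the corrected form of the conjecture suggested by Theorem \ref{thm3}. We do not prove it.

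\begin{conjecture}\label{conj}
For fixed $d$, the constant $R_S(p\to r)$ is bounded in $q$ if and only if (\ref{eq-mt}) holds and
\[
\frac Nr+\frac kp\leq\frac{d-1}2 .
\]
\end{conjecture}

For even $d$, by Theorem \ref{thm2} and interpolation, what remains of Conjecture \ref{conj} is the single estimate at $p=r=2d/(d-1)$.

\subsection*{Use of AI}
This paper was written by an AI system. The works other than \cite{ana26} are cited from memory. The only outside results used in the proofs are basic facts on quadratic forms over $\F$, including Witt's theorem and the point count in (\ref{eq-size}), and the Riesz--Thorin theorem.

\section{Preliminaries}

This section sets up the geometry of quadrics and records the standard facts about $R_S$.

\subsection{Quadrics and their bases}\label{section-base}

Let $B(v,w)=Q(v+w)-Q(v)-Q(w)$. If $S$ is a sphere, an affine subspace $\xi+W$ through $\xi\in S$ lies in $S$ exactly when $W$ is totally isotropic and orthogonal to $\xi$. By Witt's theorem $O(V)$ is transitive on $S$. Hence $k$ is the Witt index of $\xi^\perp$, and we may take $V_0=\F\xi\perp V_1$ with $V_1$ anisotropic. If $S$ is a paraboloid, its affine subspaces are the graphs of $Q$ over the cosets of totally isotropic subspaces of $V$. Hence $k$ is the Witt index of $V$, and $V_0$ is anisotropic.

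In both cases the anisotropic space has dimension $b-1$, which is at most $2$, and $S_0$ contains no line. There is only one anisotropic plane over $\F$ up to isometry. So, after scaling $Q$, the quadric $S^{(d)}$ of \S\ref{intro} is unique, and its base is $S^{(3)}$.

A paraboloid has $q^{d-1}$ points, and a sphere has $q^{d-1}\pm q^{\lfloor(d-1)/2\rfloor}$ points \cite[Theorems 6.26 and 6.27]{ln97}. Since $q\geq3$,
\begin{equation}\label{eq-size}
\tfrac23q^{d-1}\leq|S|\leq\tfrac43q^{d-1},\qquad\tfrac23q^{b-1}\leq|S_0|\leq\tfrac43q^{b-1}.
\end{equation}

\subsection{Restriction constants}\label{section-constants}

For any nonempty finite set $Y$, the space $L^p(Y)$ is taken with the uniform probability measure. The constants $R_S(p\to r)$ are invariant under linear equivalence and do not increase with $r$. Clearly $R_S(1\to\infty)\leq1$ and $R_S(2\to\infty)\leq1$. By duality,
\begin{equation}\label{eq-dual}
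R_S(2\to r)=\sup_{g\neq0}\ \|\widehat g\|_{L^2(S)}\big/\|g\|_{r'} .
\end{equation}
The Plancherel formula reads
\begin{equation}\label{eq-plancherel}
\|\widehat g\|_{L^2(X)}=\|g\|_2,\qquad\|\E_Sf\|_2^2=\frac{q^d}{|S|}\|f\|_{L^2(S)}^2 ,
\end{equation}
and with (\ref{eq-size}) it gives
\begin{equation}\label{eq-trivial}
\|\widehat g\|_{L^2(S)}^2\leq\tfrac32q\,\|g\|_2^2 .
\end{equation}
If $r\geq2$ and $\gamma=1-2/r$, then $1/r'=\gamma+(1-\gamma)/2$. So (\ref{eq-dual}) and H\"older's inequality give, for $h\colon X_0^*\to\mathbb C$,
\begin{equation}\label{eq-base}
\|\widehat h\|_{L^2(S_0)}^2\leq R_{S_0}(2\to r)^2\,\|h\|_1^{2\gamma}\|h\|_2^{2-2\gamma}.
\end{equation}

\subsection{Cylinders}\label{section-cylinder}

A \emph{cylinder} in $S$ consists of a point $a\in X$, a subspace $D\subset X$ of dimension $N=k+b$, and a linear surjection $\pi\colon D\to X_0$ such that, for $\eta\in D$,
\[
a+\eta\in S\iff\pi(\eta)\in S_0 .
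\]
We write
\[
L=\ker\pi,\qquad A=a+D,\qquad Y=A\cap S .
\]
Then $\dim L=k$ and $|Y|=q^k|S_0|$. For $y$ in the annihilator $L^\perp\subset X^*$, define $\bar y\in X_0^*$ by $\langle\bar y,\pi(\eta)\rangle=\langle y,\eta\rangle$. The map $y\mapsto\bar y$ is onto, and its fibers are the cosets of $D^\perp$, which have $q^k$ elements.

Let $W\subset V$ be totally isotropic of dimension $k$, and let $W^\perp$ be its orthogonal complement in $V$. By Witt's theorem $W^\perp/W$ is isometric to $V_0$. Choose an isometry, and let $\pi_W\colon W^\perp\to V_0$ be the resulting map.

If $S$ is a sphere, then $a=0$, $D=W^\perp$, $\pi=\pi_W$ is a cylinder, and $L=W$.

If $S$ is a paraboloid and $v\in V$, take
\[
a=(v,Q(v)),\qquad D=W^\perp\oplus\F,\qquad\pi(u,\tau)=\bigl(\pi_W(u),\ \tau-B(v,u)\bigr).
\]
This is a cylinder because $Q(v+u)=Q(v)+B(v,u)+Q(u)$. Here
\[
L=\{(w,B(v,w))\mid w\in W\},\qquad A=(v+W^\perp)\times\F .
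\]

A \emph{random cylinder} is obtained by choosing $W$ uniformly and, for a paraboloid, choosing $v\in V$ uniformly and independently of $W$. We write $\Prob$ and $\Av$ for the corresponding probability and expectation.

\section{Proof of Theorem \ref{thm1}}\label{proof-thm1}

The plan is as follows. On one cylinder, the square of the $L^2$ norm of $\widehat g$ splits exactly into contributions from functions $h_c$ on $X_0^*$, to each of which (\ref{eq-base}) applies. The $\ell^1$ norms of the $h_c$ are controlled by how $g$ meets the cosets of $L^\perp$. Their $\ell^2$ norms are controlled by the size of $\widehat g$ on $A$. For a random cylinder both quantities are small, as we deduce in \S\ref{section-descent} from the lemmas of \S\ref{two-lemmas}. The reverse passage, from $S_0$ to $S$, is in \S\ref{section-lift}.

\subsection{Two lemmas}\label{two-lemmas}

\begin{lemma}\label{lemma-isotropic}
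For $0\neq y\in V$, the probability $\Prob(y\in W^\perp)$ depends only on $Q(y)$ and is at most $2q^{-k}$.
\end{lemma}

\begin{proof}
We may assume $k\geq1$. By Witt's theorem, $O(V)$ is transitive on the possible $W$, and also on $\Omega=\{z\neq0\mid Q(z)=Q(y)\}$. So the probability equals $|\Omega\cap W^\perp|/|\Omega|$ for any fixed $W$. Write $V=(W\oplus W')\perp V_0$ with $W'$ totally isotropic, so that
\[
Q(w+w'+z)=B(w,w')+Q(z),\qquad W^\perp=W\oplus V_0 .
\]
Let $m=\dim V_0\geq1$. For each $w'\neq0$ and each $z\in V_0$, exactly $q^{k-1}$ choices of $w$ give a point of $\Omega$. Thus
\[
|\Omega\setminus W^\perp|=(q^k-1)q^{k+m-1}.
\]
Diagonalizing $Q$ on $V_0$ shows that it takes each value at most $2q^{m-1}$ times. Hence $|\Omega\cap W^\perp|\leq2q^{k+m-1}$, and the probability is at most $2/(q^k+1)$.
\end{proof}

\begin{lemma}\label{lemma-random}
A random cylinder has the following properties.
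\begin{enumerate}
\item The probability $\Prob(\xi\in Y)$ is the same for all $\xi\in S$.
\item We have $\Prob(\xi\in A)\leq2q^{-k}$ for all $\xi\in X$, except possibly for $\xi=0$ when $S$ is a sphere.
\item We have $\Prob(x\in L^\perp)\leq2q^{-k}$ for all $0\neq x\in X^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $V^*$ with $V$ by means of $B$. For a sphere, both $A$ and $L^\perp$ are $W^\perp$, and all three assertions are contained in Lemma \ref{lemma-isotropic}.

For a paraboloid, $(u,\tau)\in A$ means that $v\in u+W^\perp$. For each $W$ this has probability exactly $q^{-k}$, which proves (1) and (2). Next, $x=(y,s)\in V\oplus\F$ annihilates $L$ if and only if $y+sv\in W^\perp$. If $s\neq0$, this again has probability $q^{-k}$. If $s=0$, then $y\neq0$ and Lemma \ref{lemma-isotropic} applies.
\end{proof}

\subsection{Descent to the base}\label{section-descent}

Fix a cylinder and a function $g\colon X^*\to\mathbb C$. For each coset $c$ of $L^\perp$ in $X^*$, choose $x_c\in c$ and define $h_c\colon X_0^*\to\mathbb C$ by
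\[
h_c(z)=\sum_{y\in L^\perp,\ \bar y=z}g(x_c+y)\,\psi(-\langle y,a\rangle).
\]

\begin{remark}
For a sphere and $x_c=0$, this is $h_c(\bar y)=\sum_{w\in W}g(y+w)$. It is the $k$-fold iterate of the map in the proof of \cite[Lemma 3.4]{ana26}.
\end{remark}

\begin{lemma}\label{lemma-descent}
We have
\[
\|\widehat g\|_{L^2(Y)}^2=\sum_c\|\widehat h_c\|_{L^2(S_0)}^2,\qquad
\|\widehat g\|_{L^2(A)}^2=\sum_c\|h_c\|_2^2,\qquad
\|h_c\|_1\leq\sum_{x\in c}|g(x)| .
\]
\end{lemma}

\begin{proof}
The last assertion is the triangle inequality. For $\eta\in D$, splitting the sum that defines $\widehat g$ into cosets gives
\[
\widehat g(a+\eta)=\sum_c\psi(-\langle x_c,a+\eta\rangle)\,\widehat h_c(\pi(\eta)).
\]
Replacing $\eta$ by $\eta+\lambda$, with $\lambda\in L$, multiplies the term indexed by $c$ by $\psi(-\langle x_c,\lambda\rangle)$. Distinct cosets give distinct characters of $L$. By orthogonality,
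\[
\frac1{|L|}\sum_{\lambda\in L}|\widehat g(a+\eta+\lambda)|^2=\sum_c|\widehat h_c(\pi(\eta))|^2 .
\]
Averaging over $\pi(\eta)\in S_0$ gives the first identity. Averaging over $\pi(\eta)\in X_0$ and using the Plancherel formula on $X_0$ gives the second.
\end{proof}

The next proposition is the main step of the paper.

\begin{proposition}\label{prop-main}
Let $2\leq r\leq\infty$ and $\gamma=1-2/r$. For every $g\colon X^*\to\mathbb C$,
\[
\|\widehat g\|_{L^2(S)}^2\leq2\,R_{S_0}(2\to r)^2\,\bigl(\|g\|_2^2+8q^{-k}\|g\|_1^2\bigr)^{\gamma}\,\|g\|_2^{2-2\gamma}.
\]
\end{proposition}

\begin{proof}
For a paraboloid let $G=g$. For a sphere let $G=g-q^{-d}\sum_xg(x)$, so that $\widehat G(0)=0$ and $\widehat G=\widehat g$ away from $0$. In both cases
\[
\widehat G|_S=\widehat g|_S,\qquad\|G\|_1\leq2\|g\|_1,\qquad\|G\|_2\leq\|g\|_2 .
\]
Form the functions $h_c$ from $G$ and a random cylinder. All the sets $Y$ have the same size, so Lemma \ref{lemma-random} (1) gives $\|\widehat G\|_{L^2(S)}^2=\Av\|\widehat G\|_{L^2(Y)}^2$. Now apply Lemma \ref{lemma-descent}, then (\ref{eq-base}), then H\"older's inequality jointly in $c$ and the cylinder:
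\begin{align*}
\|\widehat g\|_{L^2(S)}^2
&=\Av\sum_c\|\widehat h_c\|_{L^2(S_0)}^2\\
&\leq R_{S_0}(2\to r)^2\Bigl(\Av\sum_c\|h_c\|_1^2\Bigr)^{\gamma}\Bigl(\Av\sum_c\|h_c\|_2^2\Bigr)^{1-\gamma}.
\end{align*}
By Lemma \ref{lemma-descent} and Lemma \ref{lemma-random} (3),
\[
\Av\sum_c\|h_c\|_1^2\leq\sum_{x,x'\in X^*}|G(x)|\,|G(x')|\,\Prob(x-x'\in L^\perp)\leq\|G\|_2^2+2q^{-k}\|G\|_1^2 .
\]
By Lemma \ref{lemma-descent}, Lemma \ref{lemma-random} (2) and (\ref{eq-plancherel}),
\[
\Av\sum_c\|h_c\|_2^2=q^{-N}\sum_{\xi\in X}\Prob(\xi\in A)\,|\widehat G(\xi)|^2\leq2q^{-N-k}\sum_{\xi\in X}|\widehat G(\xi)|^2=2\|G\|_2^2 .
\]
Here we used $N+k=d$ and, for a sphere, $\widehat G(0)=0$. Substituting these two bounds proves the proposition.
\end{proof}

Suppose that $g$ is supported on at most $m$ points, where $m\geq q^k$ is real. Then $\|g\|_1^2\leq m\|g\|_2^2$, and Proposition \ref{prop-main} gives
\begin{equation}\label{eq-local}
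\|\widehat g\|_{L^2(S)}^2\leq18\,R_{S_0}(2\to r)^2\Bigl(\frac m{q^k}\Bigr)^{\gamma}\|g\|_2^2
=18\,K_r(S_0)^2\,q\Bigl(\frac m{q^N}\Bigr)^{\gamma}\|g\|_2^2 .
\end{equation}
The equality holds because $R_{S_0}(2\to r)^2=q^{1-b\gamma}K_r(S_0)^2$.

\subsection{Lifting from the base}\label{section-lift}

Multiplying a small example by an isotropic subspace is a familiar device, used for instance for distance sets in \cite{hikr11}. Here it takes the following form.

\begin{lemma}\label{lemma-lift}
For all $1\leq p,r\leq\infty$,
\[
R_S(p\to r)\geq\tfrac12\,q^{\frac kr-\frac k{p'}}\,R_{S_0}(p\to r).
\]
\end{lemma}

\begin{proof}
Fix a cylinder and put $\alpha=|Y|/|S|$. By (\ref{eq-size}), $\alpha\geq\frac12q^{-k}$. Given $f_0\colon S_0\to\mathbb C$, define $f(a+\eta)=f_0(\pi(\eta))$ on $Y$ and $f=0$ on $S\setminus Y$. Then
\[
\|f\|_{L^p(S)}=\alpha^{1/p}\|f_0\|_{L^p(S_0)}.
\]
Summing first over the cosets of $L$ in $Y$, we find
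\[
\E_Sf(x)=
\begin{cases}
\alpha\,\psi(\langle x,a\rangle)\,\E_{S_0}f_0(\bar x),&x\in L^\perp,\\
0,&x\notin L^\perp .
\end{cases}
\]
The fibers of $x\mapsto\bar x$ have $q^k$ elements, so $\|\E_Sf\|_r=\alpha q^{k/r}\|\E_{S_0}f_0\|_r$. Hence $R_S(p\to r)\geq\alpha^{1/p'}q^{k/r}R_{S_0}(p\to r)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Since $1/r_S=\frac12-\frac1{2N}$ and $N=k+b$, we have
\[
\frac k{r_S}-\frac k2=-\frac k{2N}=\frac{b-1}2-\frac b{r_S}.
\]
So the lower bound is Lemma \ref{lemma-lift} at $(p,r)=(2,r_S)$.

For the upper bound we sort the values of $g$ by size, as is usual in this subject (cf. \cite{mt04,ikl20}). Let $s=r_S'=2N/(N+1)$, so that $(2-s)/s=1/N$. Let $\gamma=1-2/r$ and
\[
\varepsilon=\gamma-\frac1N=2\Bigl(\frac1{r_S}-\frac1r\Bigr)\in(0,1).
\]
By (\ref{eq-dual}), it suffices to show that $\|\widehat g\|_{L^2(S)}\leq6+24K_r(S_0)/\varepsilon$ when $\|g\|_s=1$.

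List the points of $X^*$ as $x_1,x_2,\dots$ so that $|g(x_i)|$ is nonincreasing. Then $|g(x_i)|\leq i^{-1/s}$, and for every real $m>0$,
\begin{equation}\label{eq-tail}
\sum_{i>m}|g(x_i)|^2\leq m^{-(2-s)/s}\sum_i|g(x_i)|^s=m^{-1/N}.
\end{equation}
Write $g=g_{\rm top}+\sum_{j\geq0}g_j+g_{\rm end}$, where $g_{\rm top}$ is the part with $i\leq q^k$, $g_{\rm end}$ is the part with $i>q^N$, and $g_j$ is the part with
\[
i>q^k\qquad\text{and}\qquad2^{-j-1}q^N<i\leq2^{-j}q^N .
\]

We have $\|g_{\rm top}\|_2\leq\|g\|_s=1$. The first inequality in (\ref{eq-local}), with $m=q^k$ and the exponent $\infty$, gives $\|\widehat g_{\rm top}\|_{L^2(S)}^2\leq18$.

By (\ref{eq-tail}), $\|g_{\rm end}\|_2^2\leq q^{-1}$. So (\ref{eq-trivial}) gives $\|\widehat g_{\rm end}\|_{L^2(S)}^2\leq\frac32$.

If $g_j\neq0$, then $m=2^{-j}q^N$ exceeds $q^k$, and $\|g_j\|_2^2\leq2^{(j+1)/N}q^{-1}$ by (\ref{eq-tail}). So (\ref{eq-local}) gives
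\[
\|\widehat g_j\|_{L^2(S)}^2\leq18\,K_r(S_0)^2\,2^{-j\gamma}\,2^{(j+1)/N}\leq36\,K_r(S_0)^2\,2^{-j\varepsilon}.
\]

By concavity, $1-2^{-\varepsilon/2}\geq\varepsilon/4$. The triangle inequality now yields
\[
\|\widehat g\|_{L^2(S)}\leq\sqrt{18}+\sqrt{3/2}+\frac{6K_r(S_0)}{1-2^{-\varepsilon/2}}\leq6+\frac{24K_r(S_0)}\varepsilon .
\]
This proves Theorem \ref{thm1}. \qed

\subsection{Proof of Corollary \ref{coro-odd}}

Put $r_d=(2d+6)/(d+1)$. This is $r_S$ for $S=S^{(d)}$, and it decreases strictly to $2$. Every $S^{(d)}$ has base $S^{(3)}$.

If the estimate holds for $d_0$, the lower bound in Theorem \ref{thm1} shows that $K_{r_{d_0}}(S^{(3)})$ is bounded. For $d\geq d_0+2$, apply the upper bound with $r=r_{d_0}$. The result is uniform in $d$, because $1/r_d-1/r_{d_0}\geq1/r_{d_0+2}-1/r_{d_0}>0$. Conversely, if $K_r(S^{(3)})$ is bounded for some $r>2$, the upper bound applies to every $d$ with $r_d<r$. \qed

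\section{Proof of Theorem \ref{thm2}}\label{proof-thm2}

In this section $d$ is even. Thus $b=2$, $k=(d-2)/2$, and $S_0$ is a conic.

\subsection{A lemma on conics}

The following estimate is due to \cite{mt04} for the parabola and \cite{ik08} for circles. We include the proof in order to have a numerical constant.

\begin{lemma}\label{lemma-conic}
We have $K_4(S_0)=R_{S_0}(2\to4)\leq(27/4)^{1/4}$.
\end{lemma}

\begin{proof}
The equality is the definition of $K_4$ for $b=2$. By the Plancherel formula,
\[
\|\E_{S_0}f\|_4^4=\frac{q^2}{|S_0|^4}\sum_{u\in X_0}\Bigl|\sum_{\substack{\xi,\xi'\in S_0\\ \xi+\xi'=u}}f(\xi)f(\xi')\Bigr|^2 .
\]
For $u\neq0$ the inner sum has at most two terms. For a parabola, this is because the first coordinate of $\xi$ satisfies a quadratic equation with nonzero leading coefficient. For a circle, $Q(\xi)=Q(u-\xi)$ places $\xi$ on the line $B(u,\xi)=Q(u)$, and $S_0$ contains no line.

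Let $\Sigma=\sum_\xi|f(\xi)|^2=|S_0|\,\|f\|_{L^2(S_0)}^2$. By the Cauchy--Schwarz inequality, the terms with $u\neq0$ contribute at most $2\Sigma^2$ to the outer sum, and the term $u=0$ contributes at most $\Sigma^2$. Hence, by (\ref{eq-size}),
\[
\|\E_{S_0}f\|_4^4\leq\frac{3q^2}{|S_0|^2}\|f\|_{L^2(S_0)}^4\leq\frac{27}4\|f\|_{L^2(S_0)}^4 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

For part (1), take $r=4$ in Proposition \ref{prop-main}, so that $\gamma=\frac12$. By Lemma \ref{lemma-conic},
\[
\|\widehat g\|_{L^2(S)}^2\leq\sqrt{27}\,\bigl(\|g\|_2+\sqrt8\,q^{-k/2}\|g\|_1\bigr)\|g\|_2 ,
\]
and we have $\sqrt{27}<6$ and $\sqrt{216}<15$.

For $d=2$, part (2) is Lemma \ref{lemma-conic}. For $d\geq4$ we have $r_S\leq3$, so $1/r_S-1/4\geq1/12$. Theorem \ref{thm1} with $r=4$ gives
\[
R_S(2\to r_S)\leq6+144\,(27/4)^{1/4}<240 .
\]

For the upper bound in part (3), fix $p\in[1,2]$ and put $r_1=p'N/(N-1)$. Apply the Riesz--Thorin theorem to the bound $R_S(1\to\infty)\leq1$, paired first with part (2) and then with $R_S(2\to2)^2\leq\frac32q$. This gives
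\[
R_S(p\to r_1)\leq240,\qquad R_S(p\to p')\leq(\tfrac32q)^{1/p'}.
\]
If $r\geq r_1$, the first bound suffices. If $p'\leq r\leq r_1$, H\"older's inequality between the two bounds gives $R_S(p\to r)\leq240\,q^{N/r-(N-1)/p'}$. Indeed, this exponent is affine in $1/r$, and it equals $0$ at $r_1$ and $1/p'$ at $p'$. If $r\leq p'$, H\"older's inequality on $X^*$ gives
\[
R_S(p\to r)\leq q^{\frac dr-\frac d{p'}}R_S(p\to p')\leq\tfrac32\,q^{\frac dr-\frac{d-1}{p'}} .
\]

The lower bounds come from the test functions of \cite{mt04}. Since $\E_S1(0)=1$, we have $R_S(p\to r)\geq1$. Let $f$ be the indicator function of an affine subspace of $S$ of dimension $i\in\{0,k\}$. Then $|\E_Sf|$ equals $q^i/|S|$ on $q^{d-i}$ points and vanishes elsewhere. By (\ref{eq-size}),
\[
R_S(p\to r)\geq q^{\frac{d-i}r}\Bigl(\frac{q^i}{|S|}\Bigr)^{1/p'}\geq\tfrac34\,q^{\frac{d-i}r-\frac{d-i-1}{p'}} .
\]
These are the two remaining terms of the maximum. \qed

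\begin{remark}
The second term in Theorem \ref{thm2} (1) is needed even for sets much smaller than $q^N$. Suppose that $q=q_0^2$ and that $S$ is defined over $\mathbb F_{q_0}$. Let $g$ be the indicator function of the annihilator, with respect to $\psi$, of the subgroup $X(\mathbb F_{q_0})$. This annihilator has $q^{d/2}$ elements, and $\widehat g$ is $q^{d/2}$ times the indicator function of $X(\mathbb F_{q_0})$. Both sides of the inequality then have order $q^{(d+1)/2}$.
\end{remark}

\section{Proof of Theorem \ref{thm3}}\label{proof-thm3}

The conditions (\ref{eq-mt}) test $\E_S$ on all of $S$ and on one affine subspace. We test it on a cylinder, which lies between the two. Its extension has support no larger than that of a single subspace, although the cylinder contains $|S_0|$ parallel subspaces.

Let $r\geq2$. The constant function $1$ on $S_0$ has norm $1$ in every $L^p(S_0)$. By H\"older's inequality on $X_0^*$, (\ref{eq-plancherel}) and (\ref{eq-size}),
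\[
R_{S_0}(p\to r)\geq\|\E_{S_0}1\|_r\geq q^{\frac br-\frac b2}\|\E_{S_0}1\|_2\geq\frac{\sqrt3}2\,q^{\frac br-\frac{b-1}2}.
\]
Lemma \ref{lemma-lift}, together with $N=k+b$ and $d=2k+b$, gives
\[
R_S(p\to r)\geq\frac{\sqrt3}4\,q^{\frac kr-\frac k{p'}+\frac br-\frac{b-1}2}\geq\frac13\,q^{\frac Nr+\frac kp-\frac{d-1}2}.
\]
On the critical line we have $N/r=(N-1)(1-1/p)$, so the exponent is
\[
\Bigl(N-1-\frac{d-1}2\Bigr)-\frac{N-1-k}p=(b-1)\Bigl(\frac12-\frac1p\Bigr).
\]
Finally, let $(p_0,r_0)$ be the point where both inequalities in (\ref{eq-mt}) are equalities. Then $r_0=2d/(d-1)>2$ and
\[
\frac12-\frac1{p_0}=\frac{N(d-1)}{2d(N-1)}-\frac12=\frac k{2d(N-1)} .
\]
If $k\geq1$ this is positive, and $R_S(p_0\to r_0)$ grows at least like a positive power of $q$. The condition $k\geq1$ means $d\geq4$ when $b=2$, and $d\geq5$ when $b=3$. This proves Theorem \ref{thm3}. \qed

\begin{proof}[Proof of Corollary \ref{coro-even}]
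The case $p\leq2$ is contained in Theorem \ref{thm2} (3). If $p>2$ and $r\geq2$, Theorem \ref{thm3} gives $R_S(p\to r)\geq\frac13q^{1/2-1/p}$. If $r<2$, then $R_S(p\to r)\geq\|\E_S1\|_2\geq(3q/4)^{1/2}$ by (\ref{eq-plancherel}) and (\ref{eq-size}).
\end{proof}

\begin{remark}
The smallest case can be checked by hand. Every paraboloid in $\F^4$ is linearly equivalent to $\xi_4=\xi_1\xi_2+\xi_3^2$, and here $(p_0,r_0)=(16/7,\,8/3)$. Let $f$ be the indicator function of $\xi_2=0$, so that $\|f\|_{L^{16/7}(S)}=q^{-7/16}$. By the evaluation of quadratic Gauss sums, $|\E_Sf(x)|=q^{-3/2}$ whenever $x_1=0$ and $x_4\neq0$. There are $q^2(q-1)$ such points, so $\|\E_Sf\|_{8/3}\geq\frac12q^{-3/8}$. The conjectured estimate thus fails by a factor of order at least $q^{1/16}$.
\end{remark}

\begin{thebibliography}{HIKR11}

\bibitem[Ana26]{ana26} U. K. Anandavardhanan, \emph{Newforms as test vectors for representations of Saito-Kurokawa type}, arXiv:2611.15483 (2026).

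\bibitem[HIKR11]{hikr11} D. Hart, A. Iosevich, D. Koh and M. Rudnev, \emph{Averages over hyperplanes, sum-product theory in vector spaces over finite fields and the Erd\H os--Falconer distance conjecture}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem[IK08]{ik08} A. Iosevich and D. Koh, \emph{Extension theorems for the Fourier transform associated with nondegenerate quadratic surfaces in vector spaces over finite fields}, Illinois J. Math. \textbf{52} (2008).

\bibitem[IK10]{ik10} A. Iosevich and D. Koh, \emph{Extension theorems for spheres in the finite field setting}, Forum Math. \textbf{22} (2010).

\bibitem[IKL20]{ikl20} A. Iosevich, D. Koh and M. Lewko, \emph{Finite field restriction estimates for the paraboloid in high even dimensions}, J. Funct. Anal. \textbf{278} (2020).

\bibitem[Koh20]{koh20} D. Koh, \emph{Conjecture and improved extension theorems for paraboloids in the finite field setting}, Math. Z. \textbf{294} (2020).

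\bibitem[KPV21]{kpv21} D. Koh, T. Pham and L. A. Vinh, \emph{Extension theorems and a connection to the Erd\H os--Falconer distance problem over finite fields}, J. Funct. Anal. \textbf{281} (2021).

\bibitem[Lew19]{lew19} M. Lewko, \emph{Finite field restriction estimates based on Kakeya maximal operator estimates}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[LN97]{ln97} R. Lidl and H. Niederreiter, \emph{Finite fields}, second edition, Cambridge University Press, 1997.

\bibitem[MT04]{mt04} G. Mockenhaupt and T. Tao, \emph{Restriction and Kakeya phenomena for finite fields}, Duke Math. J. \textbf{121} (2004).

\bibitem[PSX26]{psx26} T. Pham, C.-Y. Shen and B. Xue, preprint on the Erd\H os--Falconer distance problem in even dimensions (2026); not consulted.

\bibitem[PX26]{px26} T. Pham and B. Xue, preprint on spherical extension estimates over finite fields (2026); not consulted.

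\bibitem[RS18]{rs18} M. Rudnev and I. D. Shkredov, \emph{On the restriction problem for discrete paraboloid in lower dimensions}, Adv. Math. \textbf{339} (2018).

\end{thebibliography}

\end{document}
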